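\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fP}{\mathfrak P}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\N}{\mathrm N}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\sgn}{sgn}
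\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Dedekind Sums of Fixed Trace]{The Cauchy Law for Dedekind Sums of Fixed Trace and Two Generalizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Rademacher symbols
$$\Psi\begin{pmatrix}a&b\\c&d\end{pmatrix}=\frac{a+d}{c}-12\,s(d,c)-3,\qquad c>0,$$
of the conjugacy classes of $\SL_2(\Z)$ with one given trace $n$, divided by $\log n$, tend to a Cauchy distribution as $n\to\infty$. Sarnak and Mozzochi obtained this law after averaging over $n$. We also find the distribution of the values $\zeta(0,A)$ over the class group of a single real quadratic field, for a family of fields with small regulator. We then prove stable laws for the sums formed from higher Bernoulli functions, and a Gaussian law for cycle integrals of cusp forms. The proofs use the recently established zero-free half-plane for Dirichlet $L$-functions.
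\end{abstract}
\keywords{Dedekind sums, Rademacher symbol, closed geodesics, real quadratic fields}
\subjclass{11F20, 11R11, 37A44}
\maketitle

\section{Introduction}

\begin{defi}
Put $((x))=x-\lfloor x\rfloor-\frac12$ for $x\notin\Z$ and $((x))=0$ for $x\in\Z$. For coprime $d$ and $c\geq1$, let
$$s(d,c):=\sum_{j\bmod c}((j/c))\,((dj/c)).$$
The Rademacher symbol of $M=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$, $c\neq0$, is
\begin{equation}\label{Psi}
\Psi(M):=\frac{a+d}{c}-12\sgn(c)\,s(d,|c|)-3\sgn(c(a+d)).
\end{equation}
\end{defi}

Franel's evaluation of $\int_0^1((ax))((bx))\,dx$ leads to the reciprocity law for the Dedekind sums $s(d,c)$, and that law shows that $\Psi(M)$ is an integer \cite{rg}. In proving McIntosh's conjecture, B.~C.~Berndt, L.~Xie, and A.~Zaharescu \cite{bxz} found integrality theorems for integrals of longer products of Bernoulli functions. Theorems of this kind control denominators. They leave open how the resulting integers are distributed.

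We study this question for $\Psi$, which is a conjugacy invariant with two further meanings. By \'E.~Ghys \cite{ghys}, it is the linking number of a closed geodesic of the modular surface with the trefoil. By C.~Meyer \cite{meyer}, it equals $12\,\zeta(0,A)$, where $A$ is the associated narrow ideal class of a real quadratic field. I.~Vardi \cite{vardi} discovered that $s(d,c)/\log c$ has a Cauchy distribution, and P.~Sarnak \cite{sarnak} and C.~J.~Mozzochi \cite{mozzochi} proved the following analogue.

\begin{theorem}[Sarnak, Mozzochi]\label{SM}
Let $M$ run over the primitive conjugacy classes with $2<\operatorname{tr}M\leq Y$. As $Y\to\infty$, the proportion with $\Psi(M)\leq x\log\operatorname{tr}M$ tends to $\frac12+\frac1\pi\arctan\frac{\pi x}{6}$.
\end{theorem}

Theorem \ref{SM} mixes the ideal classes of about $Y$ different fields, and so it says nothing about any one of them. Is the average over the trace necessary? For Vardi's theorem, the average over $c$ has just been removed \cite{fixed}. For one discriminant, W.~Duke \cite{duke} proved that the closed geodesics are equidistributed when taken together, but this does not describe how an integral varies from one geodesic to another. Our main goal is to show that no average is needed. If $\mathcal C_n$ is the set of conjugacy classes of $\SL_2(\Z)$ with trace $n$, then
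\begin{equation}\label{main}
\lim_{n\to\infty}\frac{\#\{M\in\mathcal C_n:\Psi(M)\leq x\log n\}}{\#\mathcal C_n}=\frac12+\frac1\pi\arctan\frac{\pi x}{6}.
\end{equation}
We deduce \eqref{main} from Theorem \ref{cauchy}, which concerns the class group of one discriminant. That theorem also gives the distribution of the minima of the quadratic forms of this discriminant.

What happens if $((x))$ is replaced by higher Bernoulli functions? The resulting sums give the values $\zeta(1-k,A)$ \cite{siegel,dukerad}, and in Theorem \ref{stable} we show that they obey stable laws of index $1/k$. All of these numbers are cycle integrals of Eisenstein series, and one may ask lastly about cusp forms. Here the law is Gaussian; see Theorem \ref{clt}. For our discriminants, this answers a nonvanishing question of P.~Michel, which P.~Constantinescu and A.~C.~Nordentoft \cite{cn} treated on average.

All three laws come from Theorem \ref{mixing}, which states that any fixed number of well separated points on a random closed geodesic of discriminant $D$ are almost independent. For two points, this is a real quadratic form of the mixing conjecture of Michel and Venkatesh \cite{mv}. In the imaginary quadratic case, that conjecture was proved by Khayutin \cite{khayutin} under hypotheses on splitting and exceptional zeros, by Blomer, Brumley, and Khayutin \cite{bbk} under the Riemann hypothesis for automorphic $L$-functions, and by Kim \cite{kim} without a rate. We need arbitrarily many points, and an error smaller than every power of $1/\log D$.

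Several ideas in the proof are borrowed. The use of split primes is Linnik's (see \cite{emv}), and an average over products of split primes also appears in \cite{kim}. Lemma \ref{dense} follows the pattern of Edixhoven's work \cite{edixhoven} on the Andr\'e--Oort conjecture. Lemma \ref{sieve} is an inverse sieve theorem of the type proved by Helfgott and Venkatesh \cite{hv} and Walsh \cite{walsh}, and we prove it by the determinant method \cite{bp}. Deriving a Cauchy law from large excursions into the cusp is a familiar device; compare \cite{glj,fixed}. The cumulant argument in Section 4 is that of Bj\"orklund and Gorodnik \cite{bg}.

One input is a recent preprint, namely the zero-free half-plane of \cite{openai}. It is used only to obtain \eqref{primes} and \eqref{volume}. Our limit laws do not cover discriminants whose regulator is as large as a power of $D$.

\section{Multiple Mixing for One Discriminant}

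Let $D>0$ be a nonsquare discriminant, and let $\OO$ be the order of discriminant $D$ in $K=\Q(\sqrt D)\subset\R$. We write $\alpha'$ for the conjugate of $\alpha$ and $\N$ for the norm. Let $h$ be the narrow class number of $\OO$, and let $\varepsilon>1$ be its least unit of norm $1$. Put
\begin{equation}\label{mD}
T:=2\log\varepsilon\geq\log D,\qquad m(D):=\min\{|\N\lambda|:\lambda\in\OO,\ \lambda\notin\Z\cdot\varepsilon^{\Z}\}\leq D.
\end{equation}

Let $G=\SL_2(\R)$ and $X=\SL_2(\Z)\backslash G$, with invariant probability measure $\mu$. The space $X$ is the unit tangent bundle of the modular surface. It is also the space of lattices $\Z^2g$ of row vectors, up to homothety. The geodesic flow is $x\mapsto xa_t$, where $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. Distances are measured in a fixed left invariant Riemannian metric on $G$, so that $x\mapsto xa_t$ has Lipschitz constant $O(e^{|t|})$.

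The map $\alpha\mapsto(\alpha,\alpha')$ turns each invertible fractional $\OO$-ideal $\fa$ into a lattice. The points $\fa a_t$ form a subset $\cP$ of $X$. It consists of $h$ closed orbits of length $T$, one for each narrow class $A$. Let $\nu$ be arc length on $\cP$, divided by $hT$. For an invertible ideal $\fn$ and $x=\fa a_t$, put $x\fn:=(\fa\fn)a_t$. The map $x\mapsto x\fn$ commutes with the flow and preserves $\nu$.

\begin{theorem}\label{mixing}
For each $k\geq1$ there is a constant $c=c(k)\in(0,1)$ with the following property. Let $3\leq W\leq m(D)$, and let $t_1,\dots,t_k$ have pairwise distances at least $\log W$ in $\R/T\Z$. If $F:X^k\to[-1,1]$ has Lipschitz constant at most $W^c$, then
$$\int F(xa_{t_1},\dots,xa_{t_k})\,d\nu(x)=\int F\,d\mu^k+O_k\left((\log D)^2\exp\left(-\frac{c\log W}{\log\log D}\right)\right).$$
\end{theorem}

We use two known results. The first is that no Dirichlet $L$-function vanishes in $\re s>7/8$ \cite{openai}. By the explicit formula, the character $\chi_D=(D/\cdot)$ therefore satisfies $\sum_{p\leq Y}\chi_D(p)\log p\ll Y^{7/8}\log^2(DY)$. Let $\cL=\cL(L)$ be the set of primes $\ell\in(L,2L]$ with $\chi_D(\ell)=1$. It follows that, for large $D$,
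\begin{equation}\label{primes}
|\cL|\geq\frac{L}{3\log L}\qquad\text{if } L\geq(\log D)^{20}.
\end{equation}
Partial summation and the class number formula also give
\begin{equation}\label{volume}
hT=2\sqrt D\,L(1,\chi_D)\gg\sqrt D/\log D.
\end{equation}
For each prime $\ell$ with $\chi_D(\ell)=1$, we fix a factorization $\ell\OO=\fl\fl'$.

Secondly, for squarefree $P$, let $X_P=\Gamma_0(P)\backslash G$. This is the space of pairs of lattices $\Lambda\supset\Lambda_1$ of index $P$, up to homothety. For a prime $\ell\nmid P$, the Hecke operator averages over the $\ell+1$ pairs $(\Lambda_2,\Lambda_2\cap\Lambda_1)$, where $\Lambda_2$ has index $\ell$ in $\Lambda$. Its norm on the space $L^2_0(X_P)$ of functions of mean zero is at most $2\ell^{-1/4}$ \cite{gj,cou}. Hence, if $\cT_\ell$ applies this operator in each of $k$ variables, then
\begin{equation}\label{hecke}
\|\cT_\ell\|_{L^2_0(X_P^k)}\leq2\ell^{-1/4}.
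\end{equation}

\begin{proof}[Proof of Theorem \ref{mixing}]
Implied constants may depend on $k$. We may assume that $D$ is large and that $\log W\geq(\log\log D)^2$, since otherwise the assertion is trivial. Thus $W$ exceeds any fixed power of $\log D$.

For $x\in X$, choose measurably a representative $g(x)\in G$ such that $g(x)i$ lies in the standard fundamental domain. Put
$$y(x):=\operatorname{Im}g(x)i,\qquad \xi(x):=g(x)\infty.$$
The entries of $g(x)$ are $O(y(x)^{1/2})$. If $x=\fa a_t$, then there is a basis $\alpha,\beta$ of $\fa$ for which
\begin{equation}\label{basis}
g(x)=(\sqrt D\,\N\fa)^{-1/2}\begin{pmatrix}\alpha&\alpha'\\ \beta&\beta'\end{pmatrix}a_t,\qquad \xi(x)=\frac\alpha\beta\in K.
\end{equation}
Write $x_i=xa_{t_i}$ and $\bxi(x)=(\xi(x_1),\dots,\xi(x_k))$.

We first show that few of the points $\bxi(x)$ lie on any hypersurface of small degree. We deduce that they are well spread modulo most primes $\fl$. Lastly, we use this to compare $x\mapsto x\fl$ with the operator $\cT_\ell$.

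For $\eta=[u:v]\in\PP^1(\Z/N\Z)$, let $\Lambda_\eta=\{(m,n)\in\Z^2:mu+nv\equiv0\pmod N\}$.

\begin{lemma}\label{basic}
The following statements hold on $\cP$.

\textup{(a)} We have $\xi(x)=p/q$, where $p,q\in\OO$ and $p,p',q,q'\ll D$. Each value of $\xi$ is taken on a set of measure at most $D^{-1/4}$.

\textup{(b)} For $Y\geq2$, we have $\nu(y>Y)\ll(\log D)^{O(1)}/Y$.

\textup{(c)} Let $\fn$ be a product of prime ideals above distinct split primes, and let $N=\N\fn$. Then the sublattice $x\fn$ of $x$ is $\Lambda_\eta g(x)$, where $\eta=\xi(x)\bmod\fn$. Moreover, $g(x\fn)=N^{-1/2}\gamma g(x)$ for an integer matrix $\gamma$ of determinant $N$. If $\fl\mid\fn$, then $\gamma\bmod\ell$, acting on columns, has kernel $\xi(x)\bmod\fl$ and image $\xi(x\fn)\bmod\fl'$.

\textup{(d)} If $(\log D)^{20}\leq L\leq D^{1/4}$, then
$$\frac1{|\cL|}\sum_{\ell\in\cL}\ \max_{\zeta\in\PP^1(\F_\ell)}\nu(\xi\equiv\zeta\bmod\fl)\ll L^{-1/3},$$
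and the same is true with $\fl'$ in place of $\fl$.
\end{lemma}

\begin{proof}
(a) Take $p=\alpha\beta'/\N\fa$ and $q=\beta\beta'/\N\fa$. By \eqref{basis}, each of $p,p',q$ is $\sqrt D$ times a product of two entries of $g(x)$. Since $q$ is a nonzero integer, $y(x)^{-1}=g_{21}^2+g_{22}^2\geq2/\sqrt D$, and the bounds follow. The points with $\xi(x)=\xi_0$ lie on the geodesic from $\xi_0'$ to $\xi_0$. This geodesic meets the fundamental domain in an arc of length $O(\log D)$. Now apply \eqref{volume}.

(b) Each maximal arc of $\cP$ with $y>Y$ has length $O(\log D)$. It is determined by a form $(a,b,*)$ of discriminant $D$, where $0<|a|<\sqrt D/2Y$ and $b$ is taken modulo $2a$. The number $r(a)$ of classes $b\bmod 2a$ with $b^2\equiv D\pmod{4a}$ is multiplicative, and $r(p^j)\ll p^{\lfloor j/2\rfloor}$. Thus, for $Z\leq D$,
$$\sum_{a\leq Z}r(a)\leq Z\prod_{p\leq Z}\left(1+O(1/p)\right)\ll Z(\log D)^{O(1)}.$$
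Apply \eqref{volume} again.

(c) Under an isomorphism $\fa/\fa\fn\cong\Z/N\Z$, the images $u,v$ of $\alpha,\beta$ satisfy $[u:v]=\eta$. This gives the first assertion. The rows of $\gamma$ are then a suitable basis of $\Lambda_\eta$, which identifies the kernel. The matrix $N\gamma^{-1}$ plays the same role for the inclusion $\fa\fn\fn'\subset\fa\fn$, and its kernel modulo $\ell$ is the image of $\gamma$.

(d) This is Gallagher's larger sieve. By (a), two different values of $\xi$ are congruent modulo only $O(\log D)$ primes. If $x,x^*$ are independent with law $\nu$, then
$$\sum_{\ell\in\cL}\max_\zeta\nu(\xi\equiv\zeta\bmod\fl)^2\leq\E\,\#\{\ell\in\cL:\xi(x)\equiv\xi(x^*)\bmod\fl\}\ll\log D+LD^{-1/4}.$$
The Cauchy--Schwarz inequality and \eqref{primes} finish the proof.
\end{proof}

By the degree of a Zariski closed subset of $\PP^1(\C)^k$, we mean the sum of the degrees of its irreducible components in the Segre embedding. The group $\PGL_2(\C)^k$ preserves degrees. B\'ezout's inequality \cite{fulton} states that $\deg(V\cap V_1)\leq\deg V\deg V_1$.

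\begin{lemma}\label{dense}
There is a constant $c_*=c_*(k)\in(0,1)$ such that $\nu(\bxi\in V)\leq W^{-c_*}$ for every proper closed subset $V$ of degree at most $W^{c_*}$.
\end{lemma}

\begin{proof}
We prove this for $\dim V\leq r$, with a constant $c_r$, by induction on $r$. By Lemma \ref{basic}(a), we may take $c_0=1/8$. Let $1\leq r<k$, and put
$$L=W^{c_{r-1}/(100k)},\qquad c_r=c_{r-1}/(2200k).$$
Since $V$ has at most $W^{c_r}$ components, it suffices to prove that $\nu(\bxi\in V)\leq W^{-2c_r}=L^{-1/11}$ when $V$ is irreducible of dimension $r$. Suppose that this fails. By Lemma \ref{basic}(b), the set
$$S=\{x:\bxi(x)\in V,\ y(x_i)\leq L\text{ for all }i\}$$
then has measure $\sigma\geq L^{-1/10}$.

Choose $x\in\cP$ and $\ell_1,\ell_2\in\cL$ independently at random. By the Cauchy--Schwarz inequality,
$$\Pr(x\in S,\ x\fl_1\fl_2'\in S)=\int\Big(\frac1{|\cL|}\sum_{\ell\in\cL}1_S(x\fl)\Big)^2d\nu\geq\sigma^2.$$
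Suppose that this event occurs and that $\ell_1\neq\ell_2$. Lemma \ref{basic}(c) gives a tuple $\gamma=(\gamma_1,\dots,\gamma_k)$ of integer matrices, with determinant $\ell_1\ell_2$ and entries $O(L^2)$, such that $\bxi(x)\in V\cap\gamma^{-1}V$. There are at most $L^{9k}$ possible tuples. If $\gamma V\neq V$, then $V\cap\gamma^{-1}V$ has dimension less than $r$ and degree at most $W^{2c_r}$. By induction, its measure is at most $L^{-100k}$. Hence, with probability at least $\sigma^2/2$, the event occurs with $\ell_1\neq\ell_2$ and $\gamma V=V$. Call such a triple $(x,\ell_1,\ell_2)$ \emph{good}. Let $H\subset\PGL_2(\C)^k$ be the Zariski closure of the group generated by the tuples $\gamma$ of the good triples. Since $H$ preserves $V$, it is a proper subgroup.

We claim that $H$ maps onto each factor. A proper algebraic subgroup of $\PGL_2(\C)$ preserves a nonempty set of at most $12$ points of $\PP^1$. So, if the claim fails for the $i$-th factor, all of the $\gamma_i$ preserve such a set $Z$, which we may take in $\PP^1(\overline\Q)$. For each $\ell$, let $Z_\ell$ be the reduction of $Z$ at a fixed place above $\ell$. Take a good triple and a point $\zeta\in Z$. Either $\zeta$ reduces to the kernel of $\gamma_i\bmod\ell_1$, or $\gamma_i\zeta$ reduces to its image. By Lemma \ref{basic}(c), one of
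$$\xi(x_i)\bmod\fl_1,\qquad \xi(x_i\fl_1\fl_2')\bmod\fl_1'$$
lies in $Z_{\ell_1}$. By Lemma \ref{basic}(d) and the invariance of $\nu$, this has probability $O(L^{-1/3})$. This is less than $\sigma^2/2$, and the claim follows.

A subgroup of a finite product of perfect groups that maps onto every pair of factors is the whole product. Hence $H$ fails to map onto some pair of factors $i\neq j$. Since $\PGL_2(\C)$ is simple, Goursat's lemma shows that the image of $H$ in this pair is the graph of an automorphism. This automorphism is algebraic, and so it is inner. Because $\det\gamma_i=\det\gamma_j$, there is therefore an invertible matrix $b$ such that
\begin{equation}\label{conj}
b\gamma_i=\pm\gamma_jb
\end{equation}
for every good triple. With the signs fixed, \eqref{conj} is a linear system for $b$ with integer coefficients $O(L^2)$. The $\gamma_i$ generate a Zariski dense group, so only scalars commute with all of them, and the solutions form a line. By Cramer's rule, we may take $b$ to have integer entries $O(L^6)$.

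If $\ell_1\nmid\det b$, then comparing kernels in \eqref{conj} gives
$$\xi(x_j)\equiv b\,\xi(x_i)\pmod{\fl_1}.$$
Some $x\in S$ belongs to good triples with at least $\sigma^2|\cL|/2\geq L^{3/4}$ different primes $\ell_1$. Both sides of the congruence have height $D^{O(1)}$, so they can be congruent modulo more than $O(\log D)$ primes only if they are equal. Thus $\xi(x_j)=b\,\xi(x_i)$ for this $x$.

Write $x=\fa a_t$, and let $\alpha_i,\beta_i$ and $\alpha_j,\beta_j$ be the bases of $\fa$ given by \eqref{basis} for $x_i$ and $x_j$. Then $b\binom{\alpha_i}{\beta_i}=\lambda\binom{\alpha_j}{\beta_j}$ for some $\lambda\in K^*$. Since $\lambda\fa\subset\fa$, we have $\lambda\in\OO$. Furthermore,
$$g(x_j)^{-1}\,b\,g(x_i)=\operatorname{diag}(\lambda,\lambda')\,a_{t_i-t_j}.$$
Taking determinants, we find that $|\N\lambda|\ll L^{12}$, and so $|\N\lambda|<m(D)$. Hence $\lambda=u\varepsilon^m$ with integers $u\neq0$ and $m$, and the right side equals $u\,a_{t_i-t_j+mT}$. The entries on the left side are $O(L^7)$. It follows that
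$$|t_i-t_j+mT|\leq14\log L+O(1)<\log W,$$
contrary to the hypothesis of the theorem.
\end{proof}

\begin{lemma}\label{sieve}
Let $0<\rho\leq(\log D)^{-2}$ and $\max(\rho^{-2},(\log D)^{20})\leq L\leq D$. For each $\ell\in\cL$, let $\Omega_\ell\subset\PP^1(\F_\ell)^k$ have at most $\rho^{2k+2}(\ell+1)^k$ elements. Let $\Sigma$ be the set of points $\bxi(x)$ whose reduction modulo $\fl$ lies in $\Omega_\ell$ for at least $\rho|\cL|$ primes $\ell\in\cL$. Then $\Sigma$ lies in a proper closed subset of degree $O(L)$.
\end{lemma}

\begin{proof}
Put $d=\lceil\rho^2L\rceil$ and $M=d^k$. We show that a nonzero polynomial of degree less than $d$ in each variable vanishes on $\Sigma$. If not, there are $M$ points $(p_1/q_1,\dots,p_k/q_k)$ of $\Sigma$, written as in Lemma \ref{basic}(a), for which the $M$ rows
$$\Big(\prod_{i=1}^kp_i^{e_i}q_i^{d-1-e_i}\Big)_{0\leq e_1,\dots,e_k<d}$$
have a nonzero determinant $\Theta\in\OO$. Estimating the entries gives
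\begin{equation}\label{upper}
\log|\N\Theta|\ll Md\log D\ll\rho^2ML\log D.
\end{equation}

Let $n_\ell$ of these $M$ points reduce into $\Omega_\ell$. Modulo $\fl$, their rows span a space of dimension at most
$$|\Omega_\ell|\leq3^k\rho^2M\leq\rho M/2.$$
Hence the exponent of $\fl$ in $\Theta$ is at least $n_\ell-\rho M/2$. Since $\sum n_\ell\geq\rho M|\cL|$, we obtain from \eqref{primes} that
$$\log|\N\Theta|\geq\tfrac12\rho M|\cL|\log L\geq\rho ML/6.$$
This contradicts \eqref{upper}, because $\rho\leq(\log D)^{-2}$.
\end{proof}

We return to the theorem. After subtracting a constant and dividing by $2$, we may assume that $\int F\,d\mu^k=0$. Put
$$\rho=\exp\left(-\frac{c\log W}{\log\log D}\right),\qquad L=W^{c_*/2},\qquad R=L^{1/(100k)}.$$
We may assume that $\rho\leq(\log D)^{-2}$. Let $P$ be a product of $J=\lceil(6k+30)\log(1/\rho)\rceil$ distinct primes from $\cL((\log D)^{20})$; there are enough of them by \eqref{primes}. Then $\log P\ll c\log W$. We fix $c$ so small, in terms of $k$, that
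\begin{equation}\label{choice}
P\leq R,\qquad W^c/R\leq\rho,\qquad\nu(y>R)\leq\rho.
\end{equation}
Let $\fP$ be the product of the chosen prime ideals above the prime factors of $P$.

For $v\mid P$, define $\pi_v:X_P\to X$ by $\pi_v(\Lambda,\Lambda_1)=\Lambda_1+v\Lambda$, which has index $v$ in $\Lambda$. This map commutes with $G$. Apply it in each variable, and put
$$\Phi:=2^{-J}\sum_{v\mid P}F\circ\pi_v:X_P^k\to[-1,1].$$
For a random point of $X_P$, the images under $\pi_v$ and $\pi_w$ are, up to homothety, a random lattice and a random sublattice of index $vw/(v,w)^2$. Therefore, by \eqref{hecke} at level $1$,
\begin{equation}\label{smallPhi}
\|\Phi\|_2^2=\Big\langle\prod_{p\mid P}\frac{1+\cT_p}{2}F,\,F\Big\rangle\leq\Big(\frac23\Big)^J\leq\rho^{2k+10}.
\end{equation}

For $x\in\cP$, let $z(x)\in X_P^k$ have components $(x_i,x_i\fP)$. Then $\pi_vz(x)=(x_1\fn,\dots,x_k\fn)$, where $\fn$ is the divisor of $\fP$ of norm $v$. By the invariance of $\nu$,
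\begin{equation}\label{average}
\int F(x_1,\dots,x_k)\,d\nu=\int\frac1{|\cL|}\sum_{\ell\in\cL}\Phi(z(x\fl))\,d\nu,\qquad\cL=\cL(L).
\end{equation}

Discard those $x$ with $y(x_i)>R$ for some $i$. Their measure is at most $k\rho$. Divide the remaining points into cells, on each of which every $g(x_i)$ stays in a set of diameter at most $1/R$ and every $\xi(x_i)\bmod\fP$ is constant. For each $i$, we need $O(R^3)$ such sets and at most $P^2$ residues. Thus $R^{6k}$ cells suffice.

Fix a cell and a point $x^0$ in it. Let $\mathcal B\subset G^k$ be the product of the closed balls of radius $1/R$ about the identity. For $\eta\in\PP^1(\F_\ell)^k$, let $z_\eta$ be the Hecke neighbor of $z(x^0)$ defined by the sublattices $\Lambda_{\eta_i}g(x_i^0)$. By Lemma \ref{basic}(c), each $x$ in the cell satisfies
\begin{equation}\label{neighbor}
z(x\fl)\in z_\eta\mathcal B,\qquad\text{where }\eta=\bxi(x)\bmod\fl.
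\end{equation}
We use the maximum metric on $X^k$. By \eqref{choice}, $|\Phi(zu)-\Phi(z)|\leq\rho$ for $u\in\mathcal B$. Put
$$\Omega_\ell=\{\eta:|\Phi(z_\eta)|>2\rho\}.$$

Let $\psi$ be the probability density on $X_P^k$ of the point $z(x^0)u$, where $u$ is uniform in $\mathcal B$. The injectivity radius of $X$ is $\gg1/R$ wherever $y\leq R$, and the covering $X_P\to X$ has degree at most $P^2$. Hence $\psi\leq R^{6k}$ and $\|\psi\|_2\leq R^{3k}$. If $\eta\in\Omega_\ell$, then $|\Phi|\geq\rho$ on $z_\eta\mathcal B$. So \eqref{hecke} and \eqref{smallPhi} give
$$\frac{\rho^2|\Omega_\ell|}{(\ell+1)^k}\leq\langle\cT_\ell(\Phi^2),\psi\rangle\leq\|\Phi\|_2^2+2L^{-1/4}R^{3k}\leq3\rho^{2k+10}.$$

Lemma \ref{sieve} now applies. Together with Lemma \ref{dense}, it shows that the points of the cell with $\bxi(x)\bmod\fl\in\Omega_\ell$ for at least $\rho|\cL|$ primes have measure at most $W^{-c_*}$. Summed over the cells, this is at most $R^{6k}W^{-c_*}\leq\rho$. At all other points, \eqref{neighbor} shows that the integrand on the right side of \eqref{average} is at most $4\rho$ in absolute value. Hence \eqref{average} is $O(\rho)$, and Theorem \ref{mixing} is proved.
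\end{proof}

\section{Proof of the Cauchy Law}

For a narrow class $A$, choose a lattice $x=\Z^2g$ on its orbit. The matrix $M_A=ga_Tg^{-1}$ lies in $\SL_2(\Z)$, and we put $\Psi(A)=\Psi(M_A)$. Let $\min(A)$ be the least absolute value, at nonzero integer points, of a primitive quadratic form corresponding to $A$. For a function $f$ on $X$, write
$$\int_Af:=\int_0^Tf(xa_t)\,dt.$$
From now on, $A$ is chosen uniformly from the $h$ classes.

\begin{defi}
A sequence of discriminants $D\to\infty$ is \textbf{admissible} if
$$\frac{\log m(D)}{\log T\,\log\log D}\to\infty.$$
\end{defi}

\begin{theorem}\label{cauchy}
Along any admissible sequence, for $x\in\R$ and $u>0$,
$$\Pr\left(\frac{\Psi(A)}{T}\leq x\right)\to\frac12+\frac1\pi\arctan\frac{\pi x}{3},\qquad \Pr\left(\min(A)>\frac{u\sqrt D}{T}\right)\to e^{-6u/\pi^2}.$$
\end{theorem}

We use two more known facts. Regard a point of $X$ as a unit tangent vector $\dot z=ye^{i\phi}$ at a point $z$ of the fundamental domain with imaginary part $y$. Let $E_{2k}$ be the Eisenstein series of weight $2k$ with constant term $1$, and let $E_2^*(z)=E_2(z)-3/(\pi y)$. The transformation formula for the logarithm of the eta function gives (see \cite{dit})
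\begin{equation}\label{cycle}
\Psi(A)=\int_Af,\qquad f=\re(E_2^*(z)\dot z)=\re\dot z+O(1).
\end{equation}
Next, $L^2_0(X)$ is tempered. Hence, if $F\in L^2_0(X)$ is real and its translates under $\mathrm{SO}(2)$ span a space of bounded dimension, then \cite{chh}
\begin{equation}\label{decay}
C_F(t):=\int F(x)F(xa_t)\,d\mu\ll e^{-|t|/3}\|F\|_2^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{cauchy}]
Put $\Delta=\omega\log T\log\log D$, where $\omega\to\infty$ so slowly that
\begin{equation}\label{Delta}
\Delta=o(\log m(D)),\qquad\Delta\leq(\log T)^3.
\end{equation}
Call a tuple in $\R/T\Z$ \emph{separated} if its pairwise distances are at least $\Delta$. We need two lemmas.

\begin{lemma}\label{correlations}
Fix $k$ and $C$, and let $F,F_1,\dots,F_k$ be real functions on $X$ whose absolute values and Lipschitz constants are at most $T^C$.

\textup{(a)} If $t_1,\dots,t_k$ are separated, then $\int\prod F_i(xa_{t_i})\,d\nu=\prod\int F_i\,d\mu+O(T^{-C})$.

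\textup{(b)} If $|t|\leq2\Delta$, then $\int F(x)F(xa_t)\,d\nu=\int F(x)F(xa_t)\,d\mu+O(T^{-C})$.

\textup{(c)} If $F$ is as in \eqref{decay}, then
$$\E\Big(\int_AF\Big)^2=T\int_\R C_F(t)\,dt+o(1)\ll T\|F\|_2^2+1.$$
\end{lemma}

\begin{proof}
If $W\geq e^\Delta$, the error in Theorem \ref{mixing} is $O(T^{2-c\omega})$, which is smaller than any fixed power of $1/T$. For (a), take $W=e^\Delta$ and apply the theorem to $T^{-kC}\prod F_i$. For (b), take $k=1$ and $W=e^{3\Delta/c(1)}$, and apply it to $T^{-2C}F(x)F(xa_t)$. Both choices are allowed by \eqref{Delta}. For (c), note that
$$\E\Big(\int_AF\Big)^2=T\int_{-T/2}^{T/2}\int F(x)F(xa_t)\,d\nu\,dt.$$
We may assume that $C\geq3$. Use (b) for $|t|\leq\Delta$, and use (a) and \eqref{decay} for $|t|>\Delta$.
\end{proof}

Applying (a) with $k=1$ to a Lipschitz majorant, we see that for fixed $\delta>0$ and large $D$,
\begin{equation}\label{time}
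\E\int_A1_{y>\delta T}\ll1/\delta,
\end{equation}
with an absolute implied constant.

An \emph{excursion} is a maximal arc of an orbit on which $y>2$. An excursion of a closed orbit lifts to an arc of a semicircle in the region $\operatorname{Im}z>2$. Its \emph{width} $w$ is the terminal point of the semicircle minus the initial point. Put
$$Z_A(\varphi):=\sum\varphi(w/T),\qquad d\Pi(u):=\frac{3}{\pi^2}\frac{du}{u^2},$$
where the sum is over the excursions of the orbit $A$.

\begin{lemma}\label{poisson}
If $\varphi:\R\to\R$ is smooth and vanishes near $0$, then
$$\E\,e^{iZ_A(\varphi)}\to\exp\int_\R(e^{i\varphi}-1)\,d\Pi.$$
\end{lemma}

\begin{proof}
An excursion with $|w|>BT$ spends time $\gg1$ in the region $y>BT/4$. By \eqref{time}, such an excursion exists with probability $O(1/B)$. We may therefore assume that $\varphi$ has compact support.

Suppose that a point lies at time $t$ from the top of an excursion of width $w$. Then $w=2y/\cos\phi$ and $\sin\phi=-\tanh t$. After integrating over $\re z$, we have
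\begin{equation}\label{measure}
d\mu=\frac3\pi\,\frac{dy}{y^2}\,\frac{d\phi}{2\pi}=\frac{3}{\pi^2}\,\frac{dw}{w^2}\,dt.
\end{equation}
Fix a smooth $\beta\geq0$, supported in $[-1,1]$, with integral $1$. Let $U_\varphi=\varphi(w/T)\beta(t)$ at such points, and let $U_\varphi=0$ elsewhere. For large $T$, this is a fixed smooth function of $(y/T,\phi)$, compactly supported in $y/T>0$. Hence it is bounded and has a bounded Lipschitz constant. Moreover,
$$Z_A(\varphi)=\int_AU_\varphi,\qquad\int U_\varphi\,d\mu=\frac1T\int\varphi\,d\Pi.$$

Let $\varphi_1,\dots,\varphi_k\in C_c^\infty(\R\setminus\{0\})$. We claim that
\begin{equation}\label{factorial}
\E\sum\varphi_1(w_1/T)\cdots\varphi_k(w_k/T)\to\prod_{i=1}^k\int\varphi_i\,d\Pi,
\end{equation}
where the sum is over $k$-tuples of distinct excursions. Choose a nonnegative $\varphi_0\in C_c^\infty(\R\setminus\{0\})$ that equals $1$ on the supports of the $\varphi_i$, and write $U_i=U_{\varphi_i}$.

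First, for each fixed $j$,
\begin{equation}\label{crude}
\E\,Z_A(\varphi_0)^j=\int_{[0,T]^j}\int\prod_{i=1}^jU_0(xa_{t_i})\,d\nu\,dt_1\cdots dt_j\ll\Delta^j.
\end{equation}
Indeed, suppose that a maximal separated subtuple of $(t_1,\dots,t_j)$ has $r$ members. Then the inner integral is $O(T^{-r})$ by Lemma \ref{correlations}(a), and such tuples have volume $O(T^r\Delta^{j-r})$.

Next, let $\mathcal E$ be the event that two distinct excursions with $\varphi_0(w/T)=1$ have tops at distance at most $\Delta+2$ along the orbit. These excursions last for a time $2\log T+O(1)$, so their tops are at distance at least $\log T+2$. Also, $U_0$ is bounded by a constant times the indicator function of a set $\{y>\delta T\}$. This set is invariant under $\mathrm{SO}(2)$ and has measure $O(1/T)$. By Lemma \ref{correlations}(b) and \eqref{decay},
$$\Pr(\mathcal E)\leq T\int_{\log T}^{2\Delta}\int U_0(x)U_0(xa_t)\,d\nu\,dt\ll T\Delta\,(T^{-2}+T^{-4/3})\ll T^{-1/4}.$$

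Outside $\mathcal E$, the sum in \eqref{factorial} equals the integral of $\prod U_i(xa_{t_i})$ over the separated tuples. On $\mathcal E$, both quantities are $O(Z_A(\varphi_0)^k)$. By \eqref{crude} and the Cauchy--Schwarz inequality, $\mathcal E$ contributes $O(\Delta^kT^{-1/8})=o(1)$ to their expectations. The separated tuples have volume $(1+o(1))T^k$, and so \eqref{factorial} follows from Lemma \ref{correlations}(a).

Expand $Z_A(\varphi)^k$ according to which excursions coincide, and apply \eqref{factorial} to powers of $\varphi$. We find that the moments of $Z_A(\varphi)$ tend to those of $\sum\varphi(u)$, where $u$ runs over a Poisson process of intensity $\Pi$. This compound Poisson law is determined by its moments, and the lemma follows.
\end{proof}

By Lemma \ref{poisson}, the numbers $w/T$ converge to a Poisson process of intensity $\Pi$, and they do not escape to infinity. The widths of the excursions of $A$ have absolute values $\sqrt D/|a|$, where $a$ runs over the values with $|a|<\sqrt D/4$ that the corresponding form takes at primitive vectors. For large $D$, the inequality $\min(A)>u\sqrt D/T$ therefore means that no excursion has $|w|/T\geq1/u$. Since $\Pi\{v:|v|\geq1/u\}=6u/\pi^2$, the second assertion of the theorem follows.

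For the first, fix a smooth $\kappa:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $\delta>0$, put $f_\delta=f\cdot\kappa(y/\delta T)$, with $f$ as in \eqref{cycle}. The function $f_\delta$ has weights $\pm2$ under $\mathrm{SO}(2)$, and so it has mean zero. Its size and Lipschitz constant are $O(T)$, and $\|f_\delta\|_2^2\ll\delta T$. By Lemma \ref{correlations}(c),
\begin{equation}\label{low}
\limsup\ \E\Big(\frac1T\int_Af_\delta\Big)^2\ll\delta.
\end{equation}

Let $S_u$ be the semicircle from $-u/2$ to $u/2$, traversed at unit hyperbolic speed, and put
$$\varphi_\delta(u)=\int_{S_u}\re(\dot z)\,(1-\kappa(\operatorname{Im}z/\delta))\,dt.$$
This function is smooth and odd, and it vanishes for $|u|\leq2\delta$. Furthermore, $|\varphi_\delta(u)|\leq|u|$, and $\varphi_\delta(u)\to u$ as $\delta\to0$. By \eqref{cycle} and a change of scale,
$$\frac{\Psi(A)}T=\frac1T\int_Af_\delta+Z_A(\varphi_\delta)+O\Big(\frac1T\int_A1_{y>\delta T}\Big).$$
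Hence, by \eqref{time}, \eqref{low}, and Lemma \ref{poisson}, for real $\theta$,
$$\limsup\left|\E\,e^{i\theta\Psi(A)/T}-\exp\int(\cos\theta\varphi_\delta-1)\,d\Pi\right|\ll|\theta|\sqrt\delta.$$
As $\delta\to0$, dominated convergence shows that the last integral tends to
$$\frac3{\pi^2}\int_\R\frac{\cos\theta u-1}{u^2}\,du=-\frac3\pi|\theta|.$$
Since $e^{-3|\theta|/\pi}$ is the characteristic function of the stated Cauchy law, Theorem \ref{cauchy} is proved.
\end{proof}

\begin{cor}\label{trace}
Formula \eqref{main} holds for every real $x$, as $n\to\infty$ through all integers.
\end{cor}

\begin{proof}
We first recall a classical bound. Let $\lambda$ be as in \eqref{mD}. After multiplying by a power of $\varepsilon$, we may assume that $\varepsilon^{-1}\leq|\lambda/\lambda'|\leq\varepsilon$. Since $\lambda\notin\Z$, we have $D\leq(\lambda-\lambda')^2\leq|\N\lambda|(\varepsilon+\varepsilon^{-1}+2)$. Thus,
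\begin{equation}\label{lowerm}
m(D)\geq\frac{D}{\varepsilon+\varepsilon^{-1}+2}.
\end{equation}

The classes in $\mathcal C_n$ correspond to the classes of forms $(c,d-a,-b)$ of discriminant $n^2-4$. Those of content $u$ correspond to the narrow classes $A$ of discriminant $D=(n^2-4)/u^2$. The matrix is then conjugate to $M_A^j$, where $\varepsilon^j+\varepsilon^{-j}=n$. Since $\Psi(M_A^j)=j\Psi(A)$ and $jT=2\log n+o(1)$,
$$\frac{\Psi(M_A^j)}{\log n}=(2+o(1))\frac{\Psi(A)}{T}.$$
If $u\leq n^{1/4}$, then $T\leq2\log n$, and \eqref{lowerm} gives $m(D)\gg n^{1/2}$. Every sequence of such discriminants is admissible, so Theorem \ref{cauchy} holds uniformly for them. Because $h\ll\sqrt D$, there are at most $n^{3/4+o(1)}$ classes with $u>n^{1/4}$. These are negligible, since \eqref{volume} gives $\gg n/\log^2n$ classes with $u=1$.
\end{proof}

\begin{example}
Let $n\to\infty$ with $n^2-4$ squarefree, and let $A$ run over the narrow ideal classes of $\Q(\sqrt{n^2-4})$. By Meyer's formula, $2\pi\,\zeta(0,A)/\log n$ tends to the standard Cauchy law. The least norm of an integral ideal in the wide class of $A$, multiplied by $12\log n/(\pi^2n)$, tends to the standard exponential law.
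\end{example}

\begin{example}
Some hypothesis on $m(D)$ is necessary. If $\OO$ has a unit of norm $-1$, as it does for $D=n^2+4$, then $m(D)=1$, and $\Psi(A)=0$ for every class $A$.
\end{example}

\section{Generalizations to Higher Bernoulli Functions and Cusp Forms}

For $k\geq2$, define
$$\Psi_k(A):=\int_A\re(E_{2k}(z)\dot z^k).$$
For fundamental $D$, the number $D^{(k-1)/2}\Psi_k(A)$ equals $\zeta(1-k,A)$ times a nonzero factor depending only on $k$. It is a combination of Dedekind sums formed from two Bernoulli functions whose indices add up to $2k$ \cite{siegel,dukerad}.

\begin{theorem}\label{stable}
Let $k\geq2$ and $b_k=(k-1)!^2/(2k-1)!$. Along any admissible sequence, $\Psi_k(A)/T^k$ converges to the stable law of index $1/k$ with characteristic function
$$\exp\left(\frac3{\pi^2}\int_\R\big(e^{i\theta b_ku^k}-1\big)\frac{du}{u^2}\right).$$
\end{theorem}

\begin{proof}
Now let $f=\re(E_{2k}(z)\dot z^k)=\re(\dot z^k)+O(1)$, and again put $f_\delta=f\cdot\kappa(y/\delta T)$. We have $|f_\delta|\ll y^k\kappa(y/\delta T)$, and the integral of this majorant against $\mu$ is $O((\delta T)^{k-1})$. Lemma \ref{correlations}(a), with one function, gives
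$$\limsup\ \E\Big|T^{-k}\int_Af_\delta\Big|\ll\delta^{k-1}.$$
As before,
$$T^{-k}\int_A(f-f_\delta)=Z_A(\varphi_\delta)+O(T^{1-k}),\qquad\varphi_\delta(u)=\int_{S_u}\re(\dot z^k)\,(1-\kappa(\operatorname{Im}z/\delta))\,dt.$$
Here $\varphi_\delta(u)\ll|u|^k$, uniformly in $\delta$. On $S_u$ we have $\dot z=(u^2/4-z^2)/u$. Thus, as $\delta\to0$,
$$\varphi_\delta(u)\to u^{1-k}\int_{-u/2}^{u/2}\Big(\frac{u^2}4-z^2\Big)^{k-1}dz=b_ku^k.$$
The function $\min(1,|u|^k)$ is integrable against $\Pi$. The theorem now follows from Lemma \ref{poisson} and dominated convergence.
\end{proof}

\begin{theorem}\label{clt}
Let $f:X\to\R$ be bounded and Lipschitz, with $\int f\,d\mu=0$, and suppose that its translates under $\mathrm{SO}(2)$ span a finite dimensional space. Along any admissible sequence, $T^{-1/2}\int_Af$ converges to the normal law with mean $0$ and variance $\int_\R C_f(t)\,dt$.
\end{theorem}

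\begin{proof}
Lemma \ref{correlations} gives the mean and the variance. It suffices to show, for each $k\geq3$, that the $k$-th cumulant of $\int_Af$ is $o(T^{k/2})$. This cumulant is the integral over $(\R/T\Z)^k$ of the joint cumulant, under $\nu$, of
\begin{equation}\label{variables}
f(xa_{t_1}),\dots,f(xa_{t_k}).
\end{equation}
Let $c=\min(c(1),\dots,c(k))$ and $\Delta_j=(3/c)^j\Delta$. The tuples whose pairwise distances are all at most $\Delta_{k^2}$ contribute $O(T\Delta^{k-1})$, which is $o(T^{k/2})$ by \eqref{Delta}.

Take any other tuple. For some $j<k^2$, none of its pairwise distances lies in $(\Delta_j,\Delta_{j+1}]$. Since $\Delta_{j+1}>2\Delta_j$, being at distance at most $\Delta_j$ is an equivalence relation on the $t_i$. There are at least two classes, and we choose one time in each. The product of any subfamily of \eqref{variables} is a product of bounded functions evaluated at these chosen times, each with Lipschitz constant $O(e^{\Delta_j})$. Apply Theorem \ref{mixing} with $W=e^{\Delta_{j+1}}$, as \eqref{Delta} permits. Up to an error $O(T^{-k})$, the expectations of these products agree with those for a family in which different classes are independent. The joint cumulant of such a family is zero. Hence these tuples contribute $O(1)$ in all, and the proof is complete.
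\end{proof}

\begin{example}
Theorem \ref{clt} applies to $f=\re(F(z)\dot z^k)$ for each holomorphic cusp form $F$ of weight $2k$. It also applies to a real Hecke--Maass cusp form $f$ with eigenvalue $\frac14+r^2$. In this case $C_f(t)=\|f\|_2^2P_{-1/2+ir}(\cosh t)$, and the variance is
$$\|f\|_2^2\left|\frac{\Gamma(\frac14+\frac{ir}2)}{\Gamma(\frac34+\frac{ir}2)}\right|^2>0.$$
Michel asked whether a real quadratic field with large class number must have a class $A$ with $\int_Af\neq0$; see \cite[Question 1.1]{cn}. Along any admissible sequence, almost every class has this property.
\end{example}

\end{document}
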